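# The sharp Berry–Esseen theorem for martingales over convex sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case error, over all convex sets, in the central limit theorem for $d$-dimensional martingales whose increments have identity conditional covariance and length $O(\sqrt d)$. For all $n$ and $d$ it has the exact order $\min\{1,(d+d^{3/4}\log n)/\sqrt n\}$. The main tool is a two-sided Gaussian comparison, valid for random quadratic variation, in which the dimension enters only through its logarithm. It gives the rate $d/\sqrt n$, up to logarithms, for Markov chains and for averaged stochastic gradient descent on least-squares problems.

## 1. Introduction

Let $Z$ be standard Gaussian in $\mathbb R^d$, and put
$$d_C(X,Y)=\sup_{A\text{ convex Borel}}|\mathbb P(X\in A)-\mathbb P(Y\in A)|.$$
This distance controls the coverage of all convex confidence regions.

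Anastasiou, Balasubramanian and Erdogdu [1] proved a martingale central limit theorem with error $d^2/\sqrt n$ for smooth test functions and applied it to averaged stochastic gradient descent (SGD). They left bounds for convex sets and better dimension dependence to future work.

### Previous results

* **Independent sums.** Bentkus [4] obtained the typical order $d^{7/4}/\sqrt n$ for $d_C$. Fang and Koike [8] obtained $d^{5/4}/\sqrt n$, up to a logarithm. Ling [10] and Zhilova [17] recently removed the factor $d^{1/4}$ from Bentkus's inequality, and Zhilova proved the sharp order $d/\sqrt n$ under fourth moments. These proofs resample independent summands.
* **Scalar martingales.** Bolthausen [5] proved the sharp rate $\log n/\sqrt n$ for bounded increments. With third moments alone the sharp rate is $n^{-1/4}$.
* **Vector martingales.** Rates close to $n^{-1/2}$ are known in Wasserstein distance [9, 14, 16] and over rectangles [15]. Over all convex sets, the best dimension-explicit bounds I know have order $n^{-1/4}$, up to logarithms [16]. They use $d_C\lesssim(d^{1/4}W_1)^{1/2}$. Even with $W_1\lesssim d/\sqrt n$, this route requires $d=o(n^{2/5})$.
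* **Averaged SGD.** Convex-distance bounds for independent data appear in [7, 13]. In fixed dimension, with polynomially decaying steps, the best possible rate is $n^{-1/2}$ for linear problems [6] and $n^{-1/4}$ for nonlinear ones [3].

### New results

**Theorem 1.** Fix $K\ge2$. Let $\mathcal M(n,d)$ consist of the martingale difference sequences $X_1,\dots,X_n$ in $\mathbb R^d$ with $\mathbb E[X_kX_k^\top\mid\mathcal F_{k-1}]=I$ and $|X_k|\le K\sqrt d$. For all $n\ge2$ and $d\ge1$,
$$\sup_{\mathcal M(n,d)}d_C\Big(\frac1{\sqrt n}\sum_{k=1}^nX_k,\ Z\Big)\asymp\min\Big\{1,\ \frac{d+d^{3/4}\log n}{\sqrt n}\Big\},$$
with constants depending only on $K$.

Thus the martingale central limit theorem holds uniformly over this class exactly when $d=o(\sqrt n)$. The factor $d^{1/4}$, which is removable for independent sums, is necessary for martingales. It multiplies only Bolthausen's term $\sqrt{d/n}\,\log n$.

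The next theorem allows random covariances. Let $S_k=\xi_1+\dots+\xi_k$ be a martingale and $V_k=\mathbb E[\xi_k\xi_k^\top\mid\mathcal F_{k-1}]$. Divide time into *epochs* by deterministic times $0=k_0<\dots<k_N=n$, and put $Q_m=\sum_{k_{m-1}<k\le k_m}V_k$. Let $h>0$ and $\kappa\ge1$, and let $\|\cdot\|$ be the operator norm.

**Condition (R).** Almost surely $|\xi_k|\le h$. There are an event $\Omega$ and $\mathcal F_{k_m}$-measurable symmetric matrices $R_m$, with $R_0=\Sigma\succ0$ deterministic, such that on $\Omega$, for all $m$,
$$\kappa^{-1}h^2I\preceq Q_m\preceq\kappa h^2I,\qquad\Big\|\sum_{i>m}Q_i-R_m\Big\|\le\kappa h^2\sqrt{N-m}.$$

So the remaining variance can be forecast up to a square-root error. For increments of length $O(\sqrt d)$, (R) covers the covariance hypotheses of [1, Corollary 2], with epochs of about $d$ steps and exact forecasts.

Write $A^\rho=\{x:\operatorname{dist}(x,A)\le\rho\}$.

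**Theorem 2.** There are $C_1,\dots,C_4$, depending only on $\kappa$, with the following property. Assume (R), let $0<\delta\le1/2$ and $\ell_\delta=\log(edn/\delta)$, and suppose $N\ge C_3\ell_\delta^3$. Put
$$\varepsilon=C_1\sqrt{\ell_\delta/N},\qquad\rho=C_2h\ell_\delta^2,\qquad G\sim N(0,\Sigma).$$
Then for every convex Borel set $A$,
$$\mathbb P(S_n\in A)\le\mathbb P((1-\varepsilon)G\in A^\rho)+\delta+\mathbb P(\Omega^c),\tag{1.1}$$
$$\mathbb P((1+\varepsilon)G\in A)\le\mathbb P(S_n\in A^\rho)+\delta+\mathbb P(\Omega^c).\tag{1.2}$$
If $D_m$ is $\mathcal F_{k_m}$-measurable and $|D_m|\le v_m$ on $\Omega$, with $v_m$ deterministic, the same holds for $S_n+\sum_mD_m$ with the additional error
$$C_4\sqrt{\ell_\delta}\sum_{m=1}^N\frac{v_m}{h\sqrt{N-m+1}}.\tag{1.3}$$

**Corollary 3 (Markov chains).** Let $(Y_k)$ be a Markov chain with any initial law, stationary law $\pi$, and kernel $P$ satisfying $\sup_{x,y}d_{TV}(P^\tau(x,\cdot),P^\tau(y,\cdot))\le1/2$. Let $g$ be $\mathbb R^d$-valued, with $\pi(g)=0$, $|g|\le K\sqrt d$, and asymptotic covariance $I$. Then for $n\ge2$,
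$$d_C\Big(\frac1{\sqrt n}\sum_{k=1}^ng(Y_k),Z\Big)\le C_{K,\tau}\frac{d\log^3n}{\sqrt n}.$$

For SGD, run
$$\theta_k=\theta_{k-1}-\eta(\nabla f(\theta_{k-1})+\zeta_k),\qquad -n_0<k\le n,$$
where $\zeta_k$ are martingale differences. Put $\bar\theta=n^{-1}\sum_{k=1}^n\theta_k$. Let $\theta^*$ minimize $f$, and write $x_k=\theta_k-\theta^*$ and $H=\nabla^2f(\theta^*)$. Assume:

* **(S1)** $K^{-1}I\preceq\nabla^2f\preceq KI$, the Hessian is $L_H$-Lipschitz with $L_H\le K$, and $|x_{-n_0}|\le1$.
* **(S2)** There are a matrix $V$ with $K^{-1}I\preceq V\preceq KI$ and a linear map $\mathcal L$ with $\|\mathcal Lx\|\le K|x|$ such that, whenever $|x_{k-1}|\le2$,
$$\mathbb E[e^{|\zeta_k|/(K\sqrt d)}\mid\mathcal F_{k-1}]\le2,\qquad\|\operatorname{Cov}(\zeta_k\mid\mathcal F_{k-1})-V-\mathcal Lx_{k-1}\|\le K|x_{k-1}|^2.$$

Well-conditioned least squares with sub-Gaussian covariates and residuals satisfies these assumptions with $L_H=0$.

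**Corollary 4 (averaged SGD).** There is $C=C(K)$ such that, if $n\ge3$ and $C\eta^{-1}\log n\le n_0\le n$, then
$$d_C\big(\sqrt n(\bar\theta-\theta^*),N(0,H^{-1}VH^{-1})\big)\le C(\log n)^C\Big(\frac{\sqrt d}{n\eta}+\eta d^{3/2}+L_H\eta d\sqrt n\Big).$$

For $L_H=0$, the step $\eta=(nd)^{-1/2}$ gives $d/\sqrt n$ up to logarithms, which is the optimal rate for a sample mean. In general, $\eta=d^{-1/4}n^{-3/4}$ gives $(d^3/n)^{1/4}$ up to logarithms. I do not claim that this last power of $d$, or the logarithms outside Theorem 1, are optimal.

### Method and standard tools

We follow the Lindeberg–Bolthausen scheme of replacing the future of the martingale by a Gaussian. The new step is to show that a suitable *power* of the Gaussian-smoothed indicator of a convex set is almost a supermartingale. This rests on a self-concordance estimate, in the spirit of Nesterov and Nemirovski. Varying the exponent in time is borrowed from hypercontractivity. The lower bound combines Bolthausen's adaptive skewness with Nazarov's polytope [11].

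Put $\Gamma=d^{1/4}$. For a nonempty convex set $A\ne\mathbb R^d$, let
$$F(x)=\sup_{|e|=1}\Big(e\cdot x-\sup_{y\in A}e\cdot y\Big)$$
be its signed distance function. It is convex and 1-Lipschitz. We use Prékopa's theorem (marginals of log-concave functions are log-concave) and the following facts.

* **(G1) Gaussian isoperimetry.** $\Phi^{-1}(\mathbb P(Z\in A^r))\ge\Phi^{-1}(\mathbb P(Z\in A))+r$.
* **(G2) Ball's inequality [2, 4].** If $G\sim N(0,\Sigma)$ and $\Sigma\succeq\sigma^2I$, then $r\mapsto\mathbb P(F(G)\le r)$ is $C\Gamma/\sigma$-Lipschitz.
* **(G3)** $d_{TV}(N(0,\Sigma),N(0,\Sigma'))\le C\sqrt d\,\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|$.

Suppose $\Sigma\succeq\kappa^{-1}I$. Applying (1.1) to $A$, (1.2) to $\{F\le-2\rho\}$, and then (G2) and (G3), gives
$$d_C(S_n,G)\le C_\kappa h\big(\sqrt{d\ell_\delta}+\Gamma\ell_\delta^2\big)+\delta+\mathbb P(\Omega^c).\tag{1.4}$$
No condition on $N$ is needed here. Indeed $Nh^2\gtrsim1$ when $\mathbb P(\Omega)>0$, so (1.4) is trivial if $N<C_3\ell_\delta^3$.

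## 2. Gaussian smoothing of a convex set

Constants in this section are absolute. Fix $L\ge2$ and put $\omega=e^{-L^2}$. For $A$ convex with nonempty interior and $T\succ0$, define
$$u_T^A(x)=\mathbb P(x+T^{1/2}Z\in A),\qquad w_T^A=-\log u_T^A .$$
The function $w_T$ is convex by Prékopa's theorem. Also $\frac12x^\top T^{-1}x-w_T(x)$ is a log-Laplace transform, hence convex. Therefore
$$0\preceq\nabla^2w_T\preceq T^{-1},\qquad|T^{1/2}\nabla w_T|^2\le2w_T.\tag{2.1}$$
The second inequality follows from the first and $w_T(x-T\nabla w_T(x))\ge0$.

**Lemma 5.** If $T\succeq\sigma^2I$ and $|e|=1$, then
$$|\partial_e^3w_T|\le\frac{3L}\sigma\Big(\partial_e^2w_T+\frac\omega{\sigma^2}\Big).$$

*Proof.* By continuity assume $T\succ\sigma^2I$. Then
$$u_T(x+\sigma re)=\int\varphi(y-r)f(y)\,dy,$$
where $\varphi=\Phi'$ and $f(y)=u_{T-\sigma^2ee^\top}(x+\sigma ye)$ is smooth, positive and log-concave. Let $X$ be obtained by centering a random variable with density proportional to $\varphi f$. Differentiating at $r=0$ gives
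$$k:=\sigma^2\partial_e^2w_T(x)=1-\mathbb EX^2,\qquad\sigma^3\partial_e^3w_T(x)=-\mathbb EX^3.$$
At other values of $r$, the first identity shows that all exponential tilts of $X$ have variance at most 1. Hence $\mathbb Ee^{sX}\le e^{s^2/2}$.

The density of $X$ has the form $p(y)=e^{-y^2/2-W(y)}$, with $W$ convex and $\mathbb EW'(X)=0$. Its Stein kernel is
$$\tau(y)=\frac1{p(y)}\int_y^\infty zp(z)\,dz=1-\frac1{p(y)}\int_y^\infty W'(z)p(z)\,dz.$$
Both $z$ and $W'(z)$ are increasing with mean zero, so $0\le\tau\le1$. Put $B=1-\tau(X)$. Integration by parts gives $\mathbb EB=k$ and $\mathbb EX^3=-2\mathbb E[XB]$.

If $k=0$ we are done. Otherwise Jensen's inequality gives
$$\exp\big(s\,\mathbb E[XB]/k\big)\le\mathbb E[Be^{sX}]/k\le e^{s^2/2}/k.$$
Optimizing over $s$ yields $|\mathbb EX^3|\le2k\sqrt{2\log(1/k)}$. This is at most $3L(k+\omega)$, as one sees by separating $k\ge\omega$ from $k<\omega$. ∎

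**Lemma 6 (changing parameters).** If $T\preceq T'\preceq\lambda T$, then $w_{T'}\ge w_T/\lambda$. If also $\beta,\beta'\in(0,2]$, $\Lambda\ge\max\{1,\lambda\beta/\beta'\}$ and
$$\rho\ge CL\sqrt{\Lambda\|T\|/\beta}\,\log\Lambda,\tag{2.2}$$
then $(u_{T'}^A)^{\beta'}\le(u_T^{A^\rho})^\beta+\omega$.

*Proof.* Put $D=T'-T$ and $w=w_{T+rD}$. The heat equation and (2.1) give
$$\partial_rw=\tfrac12\langle D,\nabla^2w-\nabla w\nabla w^\top\rangle\ge-\frac{\lambda-1}{1+r(\lambda-1)}\,w.$$
Integrating over $[0,1]$ proves the first claim.

For the second, we may assume $\beta'w_{T'}^A(x)\le L^2$. Then $w_T^A(x)\le\Lambda L^2/\beta$. The function $W=-\log\Phi$ satisfies $-(\log W)'\ge c/\sqrt{1+W}$ on $\mathbb R$, by continuity and the Gaussian tail asymptotics. By (G1), enlarging $A$ by $\rho$ increases $\Phi^{-1}(u_T(x))$ by at least $\rho/\sqrt{\|T\|}$. Thus (2.2) implies
$$w_T^{A^\rho}(x)\le w_T^A(x)/\Lambda\le\beta'w_{T'}^A(x)/\beta.\qquad∎$$

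**Lemma 7 (one step).** There are $C_0\ge1$ and $c_0\in(0,1)$ such that the following holds. Let $\xi$ be centered, with $|\xi|\le1$ and covariance $V$. Let $T\succeq\sigma^2I$, put $\epsilon=C_0L/\sigma$, and set
$$\mathcal E=\mathbb E\,u_T(x+\xi)^\beta-u_{T+\alpha V}(x)^\beta.$$

* (a) If $\epsilon\le1/4$ and $(\alpha,\beta)=(1-\epsilon,1-2\epsilon)$, then $\mathcal E\le Ce^{-L^2/4}$.
* (b) If $\epsilon\le1/4$ and $(\alpha,\beta)=(1+\epsilon,1+2\epsilon)$, then $\mathcal E\ge-Ce^{-L^2/4}$.
* (c) If $0<\alpha\le c_0\min\{1,\sigma^2/L^2\}$ and $\beta=c_0\alpha$, then $\mathcal E\le Ce^{-L^2/4}$.

*Proof.* Write $w=w_T$, and first suppose $\beta w(x)>L^2$. In (a) and (c), the function $\sqrt{\beta w}$ is 1-Lipschitz by (2.1), so $u_T(x+\xi)^\beta\le e^{-L^2/4}$. In (b), $T+\alpha V\preceq2T$, so Lemma 6 gives $u_{T+\alpha V}(x)^\beta\le e^{-L^2/2}$.

Now suppose $\beta w(x)\le L^2$. Put
$$g=\nabla w(x),\quad H=\nabla^2w(x),\quad a=g^\top Vg,\quad b=\langle H,V\rangle,$$
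and $q(y)=w(x+y)-w(x)-g\cdot y$. By (2.1),
$$|g|\le\sqrt{2/\beta}\,L/\sigma,\qquad0\le q(y)\le|y|^2/(2\sigma^2).$$
By Lemma 5, the logarithm of $r\mapsto\nabla^2w(x+ry)[y,y]+\omega|y|^2/\sigma^2$ is $z$-Lipschitz, where $z=3L|y|/\sigma$. Since $2\int_0^1(1-r)e^{-zr}dr\ge1/(1+z)$, Taylor's formula gives
$$\frac{H[y,y]}{1+z}-\frac{\omega|y|^2}{\sigma^2}\le2q(y)\le e^z\Big(H[y,y]+\frac{\omega|y|^2}{\sigma^2}\Big).\tag{2.3}$$

Let $Y\sim N(0,\alpha V)$, and define
$$I_1=\beta^{-1}\log\mathbb Ee^{-\beta(g\cdot\xi+q(\xi))},\qquad I_2=\log\mathbb Ee^{-g\cdot Y-q(Y)}.$$
The ratio of the two terms in $\mathcal E$ is $e^{\beta(I_1-I_2)}$. It therefore suffices to prove $\beta(I_1-I_2)\le C\omega$ in (a) and (c), and $\beta(I_1-I_2)\ge-C\omega$ in (b).

For a nonnegative quadratic form $Q$, we have $\mathbb EQ(Y)^2\le3(\mathbb EQ(Y))^2$. By Cauchy–Schwarz,
$$\mathbb E[Q(Y)e^{s|Y|}]\lesssim\mathbb EQ(Y)\qquad\text{whenever }s^2\alpha\lesssim1.\tag{2.4}$$

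*Cases (a) and (b).* Put $\nu=L/\sigma$. Then $|g|\le2\nu$, $q(y)\le\nu^2|y|^2$ and $a+b\lesssim\nu^2$. For $s\in[1/2,2]$, expansion of the exponential and (2.3) give
$$e^{-s(g\cdot y+q(y))}=1-s\,g\cdot y+\tfrac{s^2}2(g\cdot y)^2-\tfrac s2H[y,y]+O\Big(e^{C|y|}\big[\nu(g\cdot y)^2+\nu H[y,y]+\omega\big]\Big).$$
Take expectations, using (2.4), and then logarithms. Up to errors $O(\nu(a+b)+\omega)$,
$$I_1=\tfrac12(\beta a-b),\qquad I_2=\tfrac\alpha2(a-b).$$
The difference of these main terms is $-\epsilon(a+b)/2$ in (a) and $+\epsilon(a+b)/2$ in (b). For large $C_0$ it dominates the error $O(\nu(a+b))$.

*Case (c).* Here $\beta|g|\le1$ and $\beta q(\xi)\le1$, so
$$e^{-\beta(g\cdot\xi+q(\xi))}\le1-\beta g\cdot\xi+\beta^2(g\cdot\xi)^2-\beta q(\xi)/6.$$
By (2.3),
$$I_1\le\beta a-\frac b{12(1+3L/\sigma)}+\frac\omega{\sigma^2}.$$
A Gaussian shift, Jensen's inequality and the convexity of $q$ give
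$$I_2\ge\frac{\alpha a}2-\mathbb Eq(Y-\alpha Vg)\ge\frac{\alpha a}2-\frac12\mathbb Eq(2Y)-\frac12q(-2\alpha Vg).$$
We have $\frac12q(-2\alpha Vg)\le\alpha^2a/\sigma^2\le\alpha a/4$. By (2.3) and (2.4), $\mathbb Eq(2Y)\lesssim\alpha(b+\omega/\sigma^2)$. Finally $\beta\le\alpha/4$ and $\alpha\le4c_0/(1+3L/\sigma)$. So for small $c_0$ we get $I_1-I_2\lesssim\omega/\sigma^2$. This suffices because $\beta\le\sigma^2$. ∎

## 3. Proof of Theorem 2

Constants now depend on $\kappa$. Rescale so that $h=1$. Take $L^2=C\ell_\delta$ so large that $3n$ errors of size $O(e^{-L^2/4})$ sum to at most $\delta/2$.

### The scheme

We group the epochs into consecutive *blocks*. Each block has a deterministic convex set $B$, numbers $\alpha,\beta$, and a matrix $T$ known at its start. During the block we follow
$$U_k=\big(u_{T_k}^B(S_k)\big)^\beta,\qquad T_k=T-\alpha\sum_{i\le k,\ i\text{ in the block}}V_i.$$
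The matrix $T_k$ is $\mathcal F_{k-1}$-measurable and $T_{k-1}=T_k+\alpha V_k$. So Lemma 7 applies conditionally at each step. Between blocks we change parameters by Lemma 6, and we call the radius in (2.2) the *cost* of the change.

To handle $\Omega$, put $\Omega_k=\{\mathbb P(\Omega\mid\mathcal F_k)>0\}$. Up to null sets, this is the smallest $\mathcal F_k$-event containing $\Omega$. These events decrease, and any $\mathcal F_k$-measurable inequality valid on $\Omega$ is valid on $\Omega_k$. We telescope $\mathbb E[U_k1_{\Omega_k}]$ for (1.1) and $\mathbb E[(1-U_k)1_{\Omega_k}]$ for (1.2). It is thus enough to verify the hypotheses of the lemmas on $\Omega$, at the price of the term $\mathbb P(\Omega^c)$.

Let $Q(r)$ be the sum of the last $r$ matrices $Q_m$, and let $R(r)=R_{N-r}$. Put
$$a=\frac{c_0}{16\kappa^2},\qquad r_*=\lceil C_*L^4\rceil,\qquad M=\frac{4\kappa^2r_*}a .$$
The constant $C_*$ is chosen large after the constants $c_1,C'$ below, and $C_3$ is chosen last. Then $N\ge2r_*$ and $r_*\lesssim L\sqrt N$. For $r\ge r_*$,
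$$\frac r{2\kappa}I\preceq R(r)\preceq2\kappa rI,\qquad R(r)^2(R(r)+MI)^{-1}\succeq4c_1rI,$$
with a small $c_1=c_1(\kappa)>0$.

Divide all but the last $r_*$ epochs into $O(\log N)$ *main blocks*. In each, the number of remaining epochs falls from some $r$ to some $r'$, with
$$\frac{c_1r}{4\kappa}\le r-r'\le\frac{c_1r}\kappa.$$
In such a block take $\sigma^2=c_1r$ and $\epsilon_r=C_0L/\sigma$.

### Proof of (1.1)

The sets $B$ will be enlargements of $A$. They shrink by the cost at each change and end at $A^1$.

**Main blocks.** Take $(\alpha,\beta)=(1-\epsilon_r,1-2\epsilon_r)$ and
$$T=T(r):=R(r)^2(R(r)+MI)^{-1}-C'L\sqrt r\,I.$$
For large $C_*$, we have $T(r)\succeq3c_1rI$. Hence $T_k\succeq\sigma^2I$ throughout the block, and Lemma 7(a) applies.

Write $R^2(R+MI)^{-1}=R-\Psi(R)$, where $\Psi(R)=MI-M^2(R+MI)^{-1}$. On positive semidefinite matrices, $\Psi$ preserves order, is 1-Lipschitz by the resolvent identity, and lies between $0$ and $MI$. If $T^-$ is the value of $T_k$ at the end of the block, (R) gives
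$$T(r')-T^-=C'L(\sqrt r-\sqrt{r'})I+\Psi(Q(r))-\Psi(Q(r'))+E,$$
where $\|E\|\le4\kappa\sqrt r+\epsilon_r\kappa r$. For large $C'$, therefore,
$$0\preceq T(r')-T^-\preceq(CL\sqrt r+M)I.$$
Lemma 6 applies with $\Lambda=1+O(L/\sqrt r+r_*/r)$, at cost $O(L^2+Lr_*/\sqrt r)$. These costs sum to $O(L^4)$.

At the start, $(1-\varepsilon)^2\Sigma\preceq T(N)\preceq\Sigma$ if $C_1$ is large. So the change from covariance $(1-\varepsilon)^2\Sigma$ and exponent 1 to the first block costs $O(L^2)$. At the end of the main blocks, $T^-\preceq T(r_*)\preceq ar_*I$.

**Final blocks.** A smoothed indicator can be tiny at points of $A$, so we must drive the smoothing almost to zero. Put
$$s_i=ar_*\Big(1-\frac1{2\kappa^2}\Big)^i,$$
and let $J$ be the first index with $ds_J\le\delta/4$. Since $s_0\le n$, we have $J\lesssim L^2$ with a constant independent of $C_*$.

Divide the last $r_*$ epochs into blocks of lengths $b_0,\dots,b_{J-1}$, where
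$$b_i=\lceil c_0^{-1}\max\{s_i,L^2\}\rceil\qquad(i\ge1).$$
By the choice of $a$ and $C_*$, these lengths sum to at most $r_*/2$. The remaining length satisfies $b_0\ge r_*/2\ge c_0^{-1}\max\{s_0,L^2\}$. In block $i$ take
$$T=s_iI,\qquad\alpha_i=\frac{s_i}{2\kappa b_i},\qquad\beta_i=c_0\alpha_i,\qquad\sigma^2=\frac{s_i}2.$$
Then $T_k\succeq\sigma^2I$, so Lemma 7(c) applies. At the end of the block, $T^-\preceq s_{i+1}I\preceq2T^-$. Also $\beta_i\le2\beta_{i+1}$. Thus the next change has $\Lambda=4$ and costs $O(L\sqrt{b_i})$. By Cauchy–Schwarz these costs sum to $O(L\sqrt{Jr_*})=O(L^4)$. Entering the first final block has $\Lambda=O(1)$ and costs $O(L^3)$.

At time $n$ we have $T_n\preceq s_JI$, $B=A^1$ and $\beta\le1$. By Markov's inequality, $U_n\ge1-\delta/4$ whenever $S_n\in A$. The total cost is $O(L^4)=O(\ell_\delta^2)$. Telescoping proves (1.1).

### Proof of (1.2)

We may assume that $A$ has nonempty interior. Now the sets $B$ start at $A$ and grow by the cost at each change. Use the same main blocks, followed by a single block of $r=r_*$ epochs. Take
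$$(\alpha,\beta)=(1+\epsilon_r,1+2\epsilon_r),\qquad T(r)=R(r)+(C'L\sqrt r+M)I.$$
In every block $T_k\succeq c_1rI$, so Lemma 7(b) applies. As above,
$$0\preceq T^--T(r')\preceq CL\sqrt r\,I,\qquad\Sigma\preceq T(N)\preceq(1+\varepsilon)^2\Sigma.$$
Apply Lemma 6 with the old parameters as $(T',\beta')$, starting from $((1+\varepsilon)^2\Sigma,1)$. Each change decreases $U$ by at most $\omega$ and costs $O(L^2)$.

At time $n$, $\|T_n\|\lesssim r_*$ and $\beta\ge1$. A separating half-space shows that $U_n\le e^{-L^2/2}$ unless $\operatorname{dist}(S_n,B)\le CL\sqrt{r_*}$. Telescoping proves (1.2).

### Perturbations

At the end of each block, add its vectors $D_m$ to the current position. By (2.1), $u_T^\beta$ is $\sqrt\beta/\sigma$-Lipschitz. In every block above, $\sqrt\beta/\sigma\lesssim L/\sqrt r$, where $r$ is the number of epochs remaining at its start. For the final blocks of (1.1), this follows from $b_i\ge L^2$ and $r\lesssim L^4$. Summing gives (1.3). ∎

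## 4. Proof of Theorem 1

Inequality (1.4) already gives the upper bound up to a factor $\log n$. We remove this factor by an expansion that also yields the lower bound.

Constants now depend on $K$. Put
$$\xi_k=X_k/\sqrt n,\qquad h=K\sqrt{d/n},\qquad t_k=1-k/n,\qquad\ell=\log n.$$
Write $\gamma$ for the law of $Z$, and $u_T$ for $u_{TI}$ when $T$ is a scalar. The asserted rate is $\min\{1,h(\sqrt d+\Gamma\ell)\}$. For the upper bound we may assume that $n$ is large and $d\le\sqrt n$. There are two cases:

* **Case I:** $d>\ell^8$. Put $m=n-\lceil n/\ell\rceil$.
* **Case II:** $d\le\ell^8$. Put $m=n-\lceil\ell^{100}\rceil$.

In Case II, (1.4) gives the preliminary estimate
$$d_C(S_k,G_k)\lesssim\ell^9/\sqrt n\lesssim\ell^{-41}\sqrt{t_k},\qquad G_k=\sqrt{k/n}\,Z,\quad n/2\le k\le m.\tag{4.1}$$
The sublevel sets of $F$ and the superlevel sets of $u_T$ are convex. So (4.1) also compares expectations of functions of bounded variation of $F$ or of $u_T$.

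### Step 1: the last increments

Apply Theorem 2 to $S_n-S_m$, conditionally on $\mathcal F_m$, with epochs of between $d$ and $2d$ steps. We claim that this gives
$$\mathbb P(S_n\in A)\le\mathbb Eu_{\tau_-}^{A^\rho}(S_m)+\frac C{\sqrt n},\qquad\mathbb Eu_{\tau_+}^A(S_m)\le\mathbb P(S_n\in A^\rho)+\frac C{\sqrt n},\tag{4.2}$$
where $\tau_\pm=(1\pm\varepsilon)^2t_m$ and
$$|\tau_\pm-t_m|\le\min\{Ch,t_m/2\},\qquad\Gamma\rho\lesssim h(\sqrt d+\Gamma\log^2\ell).$$

In Case I take $\delta=1/n$. Then $N\asymp n/(d\ell)$ and $\rho\lesssim h\ell^2\le h\Gamma$, which proves the claim.

In Case II take $\delta=\ell^{-200}$, so that $\ell_\delta=O(\log\ell)$. If $|F(S_m)|>(n-m)h$, the remaining martingale cannot cross the boundary of $A$, and the Gaussian does so with probability at most $1/n$. Thus the error $\delta$ is incurred only on $\{|F(S_m)|\le(n-m)h\}$. By (4.1) and (G2), this event has probability $O(\ell^{106}/\sqrt n)$. This proves (4.2).

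### Step 2: a Lindeberg sum with a modified clock

Let $A\neq\mathbb R^d$ be closed and convex with nonempty interior. In Case II, call a step $k\le m$

* *flat* if $t_k\le\ell^{-40}\gamma(A)^2$;
* *thin* if $\ell^{40}\gamma(A)^2\le t_k\le\ell^{-40}$;
* *rough* otherwise.

In Case I all steps are rough. In both cases $\sum_{\rm rough}1/(nt_k)\lesssim\log\ell$.

Put $L_k^2=8\log(e/t_k)$. Let $\epsilon_k=ChL_k/\sqrt{t_k}$ for rough steps and $\epsilon_k=0$ otherwise. Fix a sign $s=\pm1$ and $\tau\in\{\tau_-,\tau_+\}$, and define
$$T_m=\tau,\qquad T_{k-1}=T_k+(1-s\epsilon_k)/n.$$
We have $\max_k\epsilon_k=o(1)$ and $\sum_k\epsilon_k/n\lesssim h$. Hence $T_k\asymp t_k$ and $T_0=1+O(h)$. By (G3),
$$\mathbb Eu_\tau(S_m)-\gamma(A)=\sum_{k\le m}E_k+O(h\sqrt d),\qquad E_k=\mathbb Eu_{T_k}(S_k)-\mathbb Eu_{T_{k-1}}(S_{k-1}).$$

Abbreviate $t=t_k$, $T=T_k$, $x=S_{k-1}$ and $\xi=\xi_k$. By the heat equation,
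$$u_{T_{k-1}}(x)=u_T(x)+\frac{1-s\epsilon_k}{2n}\Delta u_T(x)+\text{remainder}.\tag{4.3}$$
For flat and thin steps we also expand $u_T(x+\xi)$ to third order. We check that all these remainders sum to $O(h\sqrt d)$ in expectation.

Differentiating the Gaussian kernel and applying Cauchy–Schwarz gives
$$\|\nabla^2u_T\|_{\rm HS}\lesssim T^{-1},\qquad|\Delta^2u_T|\lesssim dT^{-2}.$$
In Case I the total remainder is therefore $O(d\ell/n)$.

In Case II, fourth derivatives in unit directions are $O(t^{-2})$. At the points involved they are $O(t^{-2}n^{-10})$ unless $|F(x)|\le\ell^5\sqrt t$, by the tail bound for $|Z|$. That event has probability $O(\ell^7\sqrt t)$ by (4.1) and (G2). The total is at most $C\sum_kh^4\ell^7t_k^{-3/2}\lesssim n^{-1/2}$.

### Step 3: rough steps

Condition on $\mathcal F_{k-1}$. Put $\sigma^2=T/2$ and $H=\nabla^2u_{T/2}(x+\sigma Z)$. For $0\le r\le1$,
$$\nabla^2u_T(x+r\xi)-\nabla^2u_T(x)=\mathbb E_Z[H(\Lambda-1)],\qquad\Lambda=e^{r\xi\cdot Z/\sigma-r^2|\xi|^2/(2\sigma^2)}.$$
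On $\{|\xi\cdot Z|\le L_k|\xi|\}$ we have $|\Lambda-1|\le\epsilon_k$. The restriction of $\Lambda-1$ to the complement has $L^2$ norm $O(he^{-L_k^2/8}/\sigma)=O(h\sqrt t)$. Moreover
$$\mathbb E_\xi\big(\mathbb E_ZH[\xi,\xi]^2\big)^{1/2}\le\big(\mathbb E|\xi|^2\,\mathbb E|H\xi|^2\big)^{1/2}\lesssim\frac{\sqrt d}{nt}.$$
Taylor's formula therefore gives
$$\Big|\mathbb E_\xi u_T(x+\xi)-u_T(x)-\frac{\Delta u_T(x)}{2n}\Big|\le\frac{\epsilon_k}{2n}\mathbb E_Z\operatorname{Tr}|H|+\frac{Ch\sqrt d}{n\sqrt t}.$$

Let $\psi(u)=u\log(1/u)$. For $u=u_{T/2}$, log-concavity gives $\nabla^2u\preceq\nabla u\nabla u^\top/u$. By (2.1), the right side has trace at most $4\psi(u)/T$. Since $\operatorname{Tr}|H|=2\operatorname{Tr}H_+-\operatorname{Tr}H$ and $\psi$ is concave,
$$\mathbb E_Z\operatorname{Tr}|H|\le-\Delta u_T(x)+8\psi(u_T(x))/T.$$
This Laplacian cancels against the change of clock in (4.3). Apart from the remainder,
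$$sE_k\le\frac{C\epsilon_k}{nt}\,\mathbb E\psi(u_T(S_{k-1}))+\frac{Ch\sqrt d}{n\sqrt t}.$$
The last terms sum to $O(h\sqrt d)$. In Case I, the bound $\psi\le1$ shows that the first terms sum to $O(h\sqrt{\ell\log\ell})=O(h\sqrt d)$.

In Case II we claim that $\mathbb E\psi(u_T(S_{k-1}))\lesssim\Gamma\sqrt t$. We may assume $\Gamma\sqrt t\le1/2$ and, by (4.1), replace $S_{k-1}$ by $G=G_{k-1}$. Outside $A$, both $u_T$ and $\psi(u_T)$ are $O(e^{-F^2/(4T)})$, so each contributes $O(\Gamma\sqrt t)$ by (G2). Inside $A$, use $\psi(u)\le1-u$ and
$$\mathbb E[1_A(1-u_T)](G)=\mathbb E[1_{A^c}u_T](G)+\mathbb P(G\in A)-\mathbb Eu_T(G)\lesssim\Gamma\sqrt t+\sqrt d\,t\lesssim\Gamma\sqrt t.$$
This proves the claim. In both cases,
$$\sum_{\rm rough}sE_k\le Ch\big(\sqrt d+\Gamma\sqrt\ell\log\ell\big).$$

### Step 4: flat and thin steps

For these steps $E_k=\frac16\mathbb E\nabla^3u_T(x)[\xi,\xi,\xi]$, apart from the remainders.

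Let $e(x)$ be a measurably chosen maximizer in the definition of $F(x)$. In a flat step, replace $A$ by the supporting half-space $\{y:F(x)+e(x)\cdot(y-x)\le0\}$. In a thin step, replace it by the empty set. The symmetric difference has $N(x,TI)$-measure
$$p(x)=\Phi(-F(x)/\sqrt T)-u_T(x)\quad\text{(flat)},\qquad p(x)=u_T(x)\quad\text{(thin)}.$$
Truncating the third Hermite polynomial shows that the replacement changes the third-order term by $O\big(h^3t^{-3/2}(\ell^{3/2}p(x)+n^{-10})\big)$.

We claim that $\mathbb Ep(S_{k-1})\lesssim\ell^{-16}\sqrt t$. By (4.1) it suffices to treat $G=G_{k-1}$. By (G3), both $\mathbb Eu_T(G)$ and $\mathbb P(G\in A)$ equal $\gamma(A)+O(\sqrt d\,t)$. Here $\sqrt d\,t\le\ell^{-16}\sqrt t$. This settles the thin steps.

For a flat step, $\mu(r)=\mathbb P(F(G)\le r)$ is log-concave by Prékopa's theorem, and $\mu(0)\gtrsim\ell^{20}\sqrt t$. By (G2),
$$\mu(r)+\mu(-r)-2\mu(0)\le\big(\sqrt{\mu(r)}-\sqrt{\mu(-r)}\big)^2\lesssim\Gamma^2r^2/\mu(0).$$
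Hence
$$\mathbb E\Phi(-F(G)/\sqrt T)=\mathbb E\mu(\sqrt TZ_1)\le\mu(0)+C\ell^{-16}\sqrt t,$$
which proves the claim. Since $nh^3\lesssim\ell^{12}/\sqrt n$, the replacement errors sum to $O(n^{-1/2})$.

For the half-space, the third-order term is explicit:
$$M_k=\frac1{6T_k^{3/2}}\mathbb E\Big[(1-z_k^2)\varphi(z_k)\,\big(e(S_{k-1})\cdot\xi_k\big)^3\Big],\qquad z_k=\frac{F(S_{k-1})}{\sqrt{T_k}}.$$
We have proved
$$s\Big(\mathbb Eu_\tau(S_m)-\gamma(A)-\sum_{\rm flat}M_k\Big)\le Ch\big(\sqrt d+\Gamma\sqrt\ell\log\ell\big).\tag{4.4}$$

### Step 5: the upper bound

We have $\mathbb E[|e\cdot\xi_k|^3\mid\mathcal F_{k-1}]\le h/n$. By (4.1) and (G2), $\mathbb E|(1-z_k^2)\varphi(z_k)|\lesssim\Gamma\sqrt{t_k}$. So
$$\sum_{\rm flat}|M_k|\lesssim\sum_{k\le m}\frac{h\Gamma}{nt_k}\lesssim h\Gamma\ell.$$
Using both signs in (4.4) gives $|\mathbb Eu_\tau^A(S_m)-\gamma(A)|\lesssim h(\sqrt d+\Gamma\ell)$, uniformly in $A$. Now apply the first inequality in (4.2) to a given convex set, and the second to its inner set $\{F\le-2\rho\}$. If the inner set has empty interior, it has Gaussian measure zero and the required inequality is trivial. Then (G2) completes the upper bound.

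### Step 6: the lower bound

Zhilova [17, Theorem 1.4(i), with $a=1$] constructs, for each $d$, a centered law with covariance $I$ and $|X|=\sqrt d$. Its normalized i.i.d. sums have convex distance at least $c\min\{1,d/\sqrt n\}$ from $Z$, for every $n$.

It remains to obtain $ch\Gamma\ell$ when $\ell\ge C\Gamma$, with $C$ large. Then $n$ is large and we are in Case II.

**The set.** We construct $A$ with
$$\gamma(A)\ge c,\qquad\gamma(-r<F\le0)\ge c\Gamma r\quad(0<r\le1/\Gamma).\tag{4.5}$$
For bounded $d$, a half-space works. For large $d$, follow Nazarov [11]. Take $J=\lfloor1/\Phi(-\Gamma)\rfloor$ independent standard Gaussian vectors $g_i$, and let $B_b=\{x:\max_ig_i\cdot x\le b\}$.

If $\big||x|-\Gamma^2\big|\le1$, then $\Gamma^3/|x|=\Gamma+y/\Gamma$ with $|y|\le2$. The Gaussian tail asymptotics give
$$\mathbb P(x\in B_{\Gamma^3}\setminus B_{\Gamma^3-\Gamma})=\exp(-e^{-y})-\exp(-e^{1-y})+o(1)\ge c.$$
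Such points $x$ have Gaussian measure bounded below. Also $\min_i|g_i|\ge\Gamma^2/2$ with probability tending to 1. So for some realization $B=B_{\Gamma^3}$, the function $\mu(r)=\gamma(F_B\le r)$ satisfies $\mu(0)-\mu(-2/\Gamma)\ge2c'$.

Choose $r_0\in(0,2/\Gamma)$ with $\mu(-r_0)=\mu(0)-c'\ge c'$. Log-concavity gives $\mu(-r_0-r)\le\mu(-r_0)e^{-c'\Gamma r/2}$. Thus $A=\{F_B\le-r_0\}$ satisfies (4.5).

**The martingale.** Take $s=-1$ and $\tau=\tau_+$. The numbers $T_k$ do not depend on the martingale. Let $Y_k$ be independent, equal to $\sqrt{2d}$ with probability $1/(2d+1)$ and to $-1/\sqrt{2d}$ otherwise. They are centered, have variance 1, and have third moment at least $\sqrt d/2$.

Let the component of $X_k$ along $e(S_{k-1})$ be $Y_k$ if $|z_k|\le1$, and $-Y_k$ otherwise. In an orthonormal basis of the orthogonal complement, use independent random signs. This sequence lies in $\mathcal M(n,d)$.

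The conditional expectation of the integrand in $M_k$ is now nonnegative. By (4.5), (G3) and (4.1), every flat step satisfies
$$M_k\gtrsim\frac h{nt_k^{3/2}}\,\mathbb P\big(-\tfrac12<z_k\le0\big)\gtrsim\frac{h\Gamma}{nt_k}.$$
The flat steps cover $t_m\le t_k\le c\ell^{-40}$, so $\sum_{\rm flat}M_k\gtrsim h\Gamma\ell$. By (4.2), (4.4) and (G2),
$$\mathbb P(S_n\in A^\rho)-\gamma(A^\rho)\ge ch\Gamma\ell-Ch\big(\Gamma^2+\Gamma\sqrt\ell\log\ell\big)\gtrsim h\Gamma\ell.\qquad∎$$

## 5. Proofs of the applications

Here $\ell=\log n$, and Theorem 2 is used with $\delta=1/n$.

### Proof of Corollary 3

Assume that the claimed bound is below 1. The function $\hat g=\sum_{j\ge0}P^jg$ satisfies $|\hat g|\lesssim\sqrt d$. Up to a term of length $O(\sqrt{d/n})$, the normalized sum equals the martingale with increments
$$\xi_k=\big(\hat g(Y_k)-P\hat g(Y_{k-1})\big)/\sqrt n.$$
Its conditional covariances are $V_k=v(Y_{k-1})/n$, where $0\preceq v\preceq CdI$ and $\pi(v)=I$. In particular $\pi(v^2)\preceq CdI$.

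Split a time interval of length $j$ into $O(\ell)$ arithmetic progressions with spacing $\lceil C\ell\rceil$. Apart from its first term, each progression can be coupled with independent samples from $\pi$, with failure probability at most $n^{-10}$. Apply the matrix Bernstein inequality [18] to each progression. With probability at least $1-1/n$, simultaneously for all intervals,
$$\Big\|\sum_{k\text{ in the interval}}(v(Y_{k-1})-I)\Big\|\lesssim\ell\sqrt{jd}+d\ell^2.$$
Take epochs of lengths between $b$ and $2b$, where $b=\lceil Cd\ell^2\rceil$. Then (R) holds with $h=\sqrt{b/n}$ and $R_m=(1-k_m/n)I$. Apply (1.4), and use (G2) for the boundary term. ∎

### Proof of Corollary 4

The notation $\tilde O$ hides powers of $\ell$. We may assume that the claimed bound is below 1. Then $1/(n\eta)$, $\eta d$ and $d/\sqrt n$ are smaller than any required fixed power of $1/\ell$. For the last of these, note that $d/\sqrt n$ is the geometric mean of the first two terms in the bound.

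**Localization.** Until $x_k$ first leaves the ball of radius 2, let $\zeta_k'$ be $\zeta_k1\{|\zeta_k|\le C\ell\sqrt d\}$ minus its conditional mean. Afterwards put $\zeta_k'=0$. Up to the exit, the conditional covariances of $\zeta_k$ and $\zeta_k'$ differ by at most $n^{-5}$. With probability $1-O(1/n)$, also $|\zeta_k-\zeta_k'|\le n^{-5}$ for all these $k$.

Let $x_k'$ be the recursion driven by $\zeta_k'$. The gradient step contracts distances by the factor $1-\eta/K$. For $\lambda=c/(\eta d\ell^2)$, Hoeffding's lemma gives
$$\mathbb E[e^{\lambda|x_k'|^2}\mid\mathcal F_{k-1}]\le\exp\big(\lambda(1-\tfrac{\eta}{2K})|x_{k-1}'|^2+C\eta\big).$$
Iterate using Jensen's inequality, and apply Markov's inequality. With probability $1-O(1/n)$,
$$|x_k'|^2\le(1-\tfrac\eta{2K})^{k+n_0}+C\eta d\ell^3\qquad\text{for all }k.\tag{5.1}$$
Since $|x_k-x_k'|=O(n^{-4})$ up to the exit, no exit occurs.

The Azuma inequality in Hilbert space [12] also gives $|\sum_{j>k}\zeta_j'|=\tilde O(\sqrt{(n-k)d})$ for all $k\ge0$, with probability $1-O(1/n)$. Let $\Omega$ be the intersection of these events. On $\Omega$, $|x_k|^2=\tilde O(\eta d)$ for $k\ge0$.

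**Linearization.** Write
$$x_k=(I-\eta H)x_{k-1}-\eta(\zeta_k'+r_k),\tag{5.2}$$
where $|r_k|\le L_H|x_{k-1}|^2+n^{-5}$ on $\Omega$. Then
$$\sqrt n(\bar\theta-\theta^*)=O(n^{-5})-\frac1{\sqrt n}\sum_{j>-n_0}W_j(\zeta_j'+r_j),\qquad W_j=\eta\sum_{k=\max(j,1)}^n(I-\eta H)^{k-j}.$$
Let $Y$ be the $\mathcal F_0$-measurable part, consisting of the initial term and the terms with $j\le0$.

**Condition (R).** For $j\ge1$, we have $W_j=H^{-1}(I-(I-\eta H)^{n-j+1})$. Its eigenvalues are comparable to $q_j=\min\{1,\eta(n-j+1)\}$. On $\Omega$, the increment $\xi_j=-W_j\zeta_j'/\sqrt n$ has conditional covariance comparable to $q_j^2I/n$. Put
$$t_k=\frac1n\sum_{j>k}q_j^2,\qquad h=\ell^{C'}\big(\sqrt{d/n}+\eta d\big).$$
Choose epochs in which $t_k$ decreases by between $h^2$ and $3h^2$. At time $k$, use the forecast $n^{-1}\sum_{j>k}W_jVW_j$. By (S2), its error is
$$\frac1n\sum_{j>k}W_j(\mathcal Lx_{j-1})W_j+\tilde O(\eta d\,t_k).$$
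We must show that this is $O(h\sqrt{t_k})$.

If $(n-k)\eta\le1$, the first term is $\tilde O(\sqrt{\eta d}\,t_k)=\tilde O(\sqrt{dt_k/n})$.

Otherwise $t_k\asymp(n-k)/n\ge1/(n\eta)$. Replacing $W_j$ by $H^{-1}$ then costs $\tilde O(\sqrt{\eta d}/(n\eta))=\tilde O(\sqrt{dt_k/n})$. Summing (5.2) gives
$$H\sum_{j>k}x_{j-1}=\frac{x_k-x_n}\eta-\sum_{j>k}(\zeta_j'+r_j)=\tilde O\big(\sqrt{(n-k)d}+(n-k)\eta d\big).$$
Since $\mathcal L$ is linear, (R) follows.

**The nonlinear terms.** Treat the terms $-W_jr_j/\sqrt n$, for $j\ge1$, as perturbations. Since $t_{j-1}\gtrsim q_j^2(n-j+1)/n$, the error (1.3) is $\tilde O(L_H\eta d\sqrt n+n^{-4})$.

Apply Theorem 2 conditionally on $\mathcal F_0$, as in (1.4). We have $\|R_0-H^{-1}VH^{-1}\|\lesssim1/(n\eta)$. By (G3), the statistic is therefore within the claimed distance of $Y+G$, where $G\sim N(0,H^{-1}VH^{-1})$ is independent of $Y$.

**Removing $Y$.** The function $u(y)=\mathbb P(y+G\in A)$ has bounded first and third directional derivatives, and $\|\nabla^2u\|_{\rm HS}\lesssim1$. For $j\le0$, we have $\|W_j\|\lesssim(1-\eta/K)^{|j|}$.

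By (5.1), on $\Omega$ the vector $Y$ differs from the martingale $-n^{-1/2}\sum_{j\le0}W_j\zeta_j'$ by $\tilde O(L_Hd/\sqrt n+n^{-4})$. By Taylor's formula, the $j$th increment of this martingale changes $\mathbb Eu$ by at most
$$C\big(\sqrt d+d\ell\sqrt{d/n}\big)\|W_j\|^2/n.$$
These changes sum to $O(\sqrt d/(n\eta))$. Hence $d_C(Y+G,G)$ also satisfies the claimed bound. ∎
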